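\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[a4paper,margin=28mm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\rne}{\mathbb{R}^{n+1}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\res}{\,\llcorner\,}
\newcommand{\oh}{\overline{h}}
\newcommand{\uh}{\underline{h}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title[Partial regularity and no mass drop for the $H^k$-flow]
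{Partial regularity and no mass drop for the flow by powers of the
mean curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A closed mean convex hypersurface in $\rne$ can be moved through
singularities with normal speed $H^k$ by elliptic regularisation. For
every $k>1$ and $2\le n\le 6$ we show that this weak flow is smooth
outside a closed set of vanishing $n$-dimensional parabolic Hausdorff
measure. The proof uses neither a monotonicity formula nor a
noncollapsing estimate. It follows that the defect measure of the
regularisation is zero, so that the classical evolution equation for
the area holds across singularities and no mass drop occurs. As a
further application we show that the arrival time satisfies a
variational principle.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\rne$ be a bounded open set whose boundary is smooth
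and has positive mean curvature, and fix $k>1$. The $H^k$-flow moves
$\p\Omega$ inwards with normal speed $H^k$. Convex hypersurfaces
contract smoothly to a point \cite{S05}, but in general one has to
expect singularities before the enclosed volume is used up. As the
motion is monotone, it can be recorded by the time $u(x)$ at which the
hypersurface passes through $x$. Where the flow is smooth, $u$ satisfies
\begin{equation}\label{star}\tag{$\star$}
 \Div\Big(\frac{Du}{|Du|}\Big)=-|Du|^{-1/k}.
\end{equation}
Schulze \cite{S08} continued the flow through singularities and used it
to prove isoperimetric inequalities. We recall his construction. He
shows that for small $\eps>0$ the problem
\begin{equation}\label{stareps}\tag{$\star_\eps$}
 \Div\bigg(\frac{Du^\eps}{\sqrt{\eps^2+|Du^\eps|^2}}\bigg)
 =-\big(\eps^2+|Du^\eps|^2\big)^{-\frac1{2k}}\ \text{ in }\Omega,
 \qquad u^\eps=0\ \text{ on }\p\Omega,
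\end{equation}
has a smooth solution $u^\eps\geq0$, which is bounded in
$C^1(\bar\Omega)$ independently of $\eps$. A \emph{weak $H^k$-flow} of
$\Omega$ is a uniform limit $u$ of such solutions along a sequence
$\eps_i\to0$.

A priori $u$ is only Lipschitz continuous. We call $x\in\Omega$
\emph{regular} if near $x$ the function $u$ is a smooth solution of
\eqref{star} with $Du\neq0$. The remaining points form the
\emph{singular set} $S$, which is closed in $\Omega$. We write
$\CH^n_{\rm par}$ for the $n$-dimensional Hausdorff measure of the metric
\[
 d_{\rm par}(x,y):=\max\big\{|x-y|,\ |u(x)-u(y)|^{1/(k+1)}\big\},
\]
which reflects the scaling of the flow. Our main result is the following.

\begin{thm}\label{t.reg}
Let $2\le n\le6$ and $k>1$, and let $u$ be a weak $H^k$-flow of
$\Omega$. Then $\CH^n_{\rm par}(S)=0$. In particular $\CH^n(S)=0$, and
the set of singular times satisfies $\CH^{n/(k+1)}(u(S))=0$.
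\end{thm}

So if $k\geq n-1$, and thus for every $k>1$ in $\R^3$, the weak flow is
a classical one outside a closed set of times of measure zero. The
theorem also decides whether area can be lost at singularities. Put
\[
 H:=|Du|^{-1/k},\qquad \nu:=-\frac{Du}{|Du|},\qquad
 \mu_t:=\CH^n\res\p^*\{u>t\}\quad(t\geq0).
\]

\begin{thm}\label{t.eq}
Under the assumptions of Theorem \ref{t.reg} we have
$\mu_0=\CH^n\res\p\Omega$ and $\mu_t=\CH^n\res\{u=t\}$ for every $t>0$.
For all $0\le t_1\le t_2$ and $\phi\in C^1(\rne)$,
\begin{equation}\label{e.main}
 \mu_{t_2}(\phi)-\mu_{t_1}(\phi)
 =-\int_{t_1}^{t_2}\!\!\int \phi H^{k+1}+H^k\lan D\phi,\nu\ran
 \,d\mu_t\,dt .
\end{equation}
\end{thm}

\begin{cor}\label{c.drop}
There is no mass drop: $\mu_t$ depends continuously on $t\geq0$, and the
area tends to zero as $t$ approaches the extinction time $\max u$.
\end{cor}

Equivalently, $u$ solves \eqref{star} in the sense of distributions on
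all of $\Omega$. This gives a variational principle of the type
introduced by Huisken and Ilmanen \cite{HI}. For Lipschitz functions $v$
let
\[
 J_u(v):=\int_\Omega |Dv|-v\,|Du|^{-1/k}\,dx .
\]

\begin{thm}\label{t.var}
Under the assumptions of Theorem \ref{t.reg}, $J_u(u)\le J_u(v)$
whenever $\{v\ne u\}\Subset\Omega$. Moreover
$\int_\Omega|Du|^{-1/k}dx=|\p\Omega|$, and
$(\eps_i^2+|Du^{\eps_i}|^2)^{-1/(2k)}\to|Du|^{-1/k}$ in $L^1(\Omega)$.
\end{thm}

For mean curvature flow, $k=1$, White \cite{W00} proved that the
singular set has dimension at most $n-1$. His proof rests on Huisken's
monotonicity formula and Brakke's regularity theorem \cite{B}. The later
approach of Haslhofer and Kleiner \cite{HK} also uses the noncollapsing
estimate of Andrews \cite{A12}. Metzger and Schulze \cite{MS} deduced
from White's theorem the case $k=1$ of \eqref{e.main} and of the
variational principle. For mean curvature flows that are not mean convex
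see Payne \cite{P}, Laux and Ullrich \cite{LU}, and Bamler and Kleiner
\cite{BK}. When $k>1$ the mean curvature obeys an equation of porous
medium type, and we know of no substitute for the tools just mentioned.
To our knowledge the best earlier regularity result is that of
\cite{S08}: if $k>n-1$, then almost every level set is of class
$C^{1,\alpha}$ away from a closed $\CH^n$-null set. This says nothing
about the exceptional times, at which a drop of mass would take place.

The plan of this paper is taken from \cite{MS}. There the possible loss
of area is expressed by a defect measure of the regularisation. This
measure lives on the singular set, and it satisfies a balance law which
does not allow it to charge a set of zero $1$-capacity. Our task is to
supply the missing regularity theory. We do so with a criterion that
involves only the absolutely continuous part of the limit measure, and
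not the defect. This is why $S$ comes out as a null set for $\CH^n$, and
not merely as a set of finite measure, which is exactly what the
capacity argument needs. The division into a flat and a doubly sheeted
case follows White \cite{W00}, and other borrowed ideas are credited
where they appear. We do not obtain White's bound $n-1$, and we leave
open the cases $n\geq7$ and $k<1$. The restriction $n\le6$ enters only
through Proposition \ref{p.static}.

\medskip\noindent{\bf Outline.}
In \S\ref{s.pre} we introduce the defect measure and collect the
integral estimates that follow from the regularisation. In \S\ref{s.flat}
we consider smooth solutions in any dimension. We show that a flow which
stays close to a half-space satisfies interior estimates, and that two
disjoint sheets cannot approach each other quickly.

In \S\ref{s.arg} we blow up at a point where the measure $H\,dx$ has
$n$-density zero. The limit is static, and is a half-space, a slab or a
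double plane. In the first two cases \S\ref{s.flat} gives regularity. To
exclude the double plane we show that any hole through the two sheets
widens rapidly. So there are no holes, the sheets are separate, and they
cannot collapse. We then remove the defect measure. Theorem \ref{t.var}
is proved in \S\ref{s.var}.

\section{Preliminaries}\label{s.pre}

We fix $k>1$ and a weak $H^k$-flow $u=\lim u_i$, where $u_i=u^{\eps_i}$.
Let
\[
 W_i:=\sqrt{\eps_i^2+|Du_i|^2},\qquad \nu_i:=-Du_i/W_i,\qquad
 H_i:=W_i^{-1/k}.
\]
Then \eqref{stareps} reads $\Div\nu_i=H_i$, and the divergence theorem
gives
\begin{equation}\label{e.L1}
 \int_\Omega H_i\,dx\le|\p\Omega| .
\end{equation}
Passing to a subsequence, we have $H_i\,dx\rightharpoonup\beta$ for a
Radon measure $\beta$ on $\Omega$. The first two lemmas adapt arguments
from \cite{ES,MS,S08}. We include the proofs for completeness.

\begin{lem}\label{l.conv}
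We have $Du\ne0$ almost everywhere, $W_i\rightharpoonup|Du|$ weakly-$*$
in $L^\infty$, $\nu_i\to\nu$ in $L^1$, and $\beta\geq H\,dx$. For every
Lipschitz function $\zeta$ with compact support in $\Omega$,
\begin{equation}\label{e.div}
 \int\zeta\,d\beta=-\int\lan D\zeta,\nu\ran\,dx .
\end{equation}
\end{lem}

\begin{proof}
Let $\xi$ be a weak-$*$ limit of $\nu_i$ along a subsequence. Then
$|\xi|\le1$, and \eqref{e.div} holds with $\xi$ in place of $\nu$. Since
$W_i=-\lan\nu_i,Du_i\ran+O(\eps_i)$, for $\phi\in C_c^1(\Omega)$ we get
\[
 \int\phi W_i\,dx=\int u_i\big(\phi H_i+\lan D\phi,\nu_i\ran\big)dx+o(1)
 \to\int u\phi\,d\beta+\int u\lan D\phi,\xi\ran dx
 =-\int\phi\lan\xi,Du\ran dx .
\]
By lower semicontinuity the weak limit $-\lan\xi,Du\ran$ of $W_i$ is at
least $|Du|$. So it equals $|Du|$, and $\xi=\nu$ where $Du\neq0$. The
function $s\mapsto s^{-1/k}$ is convex, hence $\beta\geq|Du|^{-1/k}dx$.
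In particular $Du\ne0$ almost everywhere. Thus $|\xi|=1$, and the
convergence of $\nu_i$ is strong.
\end{proof}

The \emph{defect measure} is
\[
 \gamma:=\beta-H\,dx\ \geq0 .
\]
By the coarea formula, $dx=H^k\,d\mu_t\,dt$.

\begin{lem}\label{l.int}
For almost all $t$ and $t_1<t_2$, all Lipschitz functions $\phi$ and all
$C^1$ vector fields $X$ with compact support in $\Omega$, we have
\begin{gather}
 \mu_{t_2}(\phi)-\mu_{t_1}(\phi)
 =-\int_{\{t_1<u<t_2\}}\lan D\phi,\nu\ran\,dx
  -\int_{\{t_1<u<t_2\}}\phi\,d\beta, \label{e.bal}\\
 \mu_t(\phi)\le\int_{\{u<t\}}|D\phi|\,dx\qquad\text{if }\phi\geq0,
 \label{e.out}\\
 \Big|\int\Div X-\lan D_\nu X,\nu\ran\,d\mu_t\Big|\le\int|X|H\,d\mu_t .
 \label{e.var}
\end{gather}
\end{lem}

\begin{proof}
Insert $\zeta=\phi\,\psi(u)$ in \eqref{e.div} and use the coarea formula.
Letting $\psi$ tend to the characteristic function of $(t_1,t_2)$ gives
\eqref{e.bal}. Letting it tend to that of $(-\infty,t)$ gives
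\eqref{e.out}.

The tensor $T_i=W_i(I-\nu_i\otimes\nu_i)$ satisfies $\Div T_i=H_iDu_i$
and $|T_iDu_i|\le\eps_i^2$. We test the first identity with $\psi(u_i)X$.
Since $|H_iDu_i|\le W_i^{1-1/k}$ and $s\mapsto s^{1-1/k}$ is concave,
Lemma \ref{l.conv} yields
\[
 \Big|\int\psi(u)\big(\Div X-\lan D_\nu X,\nu\ran\big)|Du|\,dx\Big|
 \le\int|\psi(u)|\,|X|\,H\,|Du|\,dx .
\]
As $\psi$ is arbitrary, \eqref{e.var} follows. The exceptional times can
be chosen independently of $\phi$ and $X$ by using countable dense
families.
\end{proof}

Inequality \eqref{e.out} expresses that $\{u>t\}$ minimizes area from
the outside. With the lower semicontinuity of perimeter it implies
\begin{equation}\label{e.area}
 \mu_t(B_r(x))\le C(n)\,r^n\qquad
 \text{for all $t$, if }B_{2r}(x)\subset\Omega .
\end{equation}
By a \emph{rescaling} of $u$ we mean a function
$v(x)=r^{-k-1}(u(x_0+rx)-t_0)$. The relations
\eqref{e.bal}--\eqref{e.area} hold for all rescalings, and we use the
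same letters $\mu_t$, $H$, $\nu$ for them. The next statement is a
version of Brakke's clearing out lemma \cite{B}.

\begin{lem}\label{l.clear}
Given $a<b$ and concentric balls $B'\Subset B$, there is $\eta>0$ with
the following property. If a rescaling $v$ is defined near $\bar B$ and
$\int_a^b\mu_t(B)\,dt\le\eta$, then $v$ takes no value in
$(\frac{a+b}2,b)$ on $B'$.
\end{lem}

\begin{proof}
Let the radii $r_l$ decrease geometrically from that of $B$ to that of
$B'$, and let the times $a_l$ increase geometrically from $a$ to
$\frac{a+b}2$. Put $r_l'=\frac12(r_l+r_{l+1})$ and
$y_l=\int_{a_l}^b\mu_t(B_{r_l})\,dt$. Let $\phi$ be a cut-off function
between $B_{r_l'}$ and $B_{r_l}$. We apply \eqref{e.bal} to
$\phi^{k+1}$, use $\beta\geq H\,dx$ and
\[
 (k+1)\phi^k|D\phi|H^k\le\tfrac12\phi^{k+1}H^{k+1}+C|D\phi|^{k+1},
\]
and average over $t_1\in(a_l,a_{l+1})$. This gives
\[
 \esssup_{a_{l+1}<t<b}\mu_t(B_{r_l'})
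 +\int_{a_{l+1}}^b\int_{B_{r_l'}}H^{k+1}d\mu_t\,dt\le C^{l+1}y_l .
\]
By \eqref{e.var}, the Sobolev inequality for integral varifolds
\cite{Al} shows
\[
 \mu_t(B_{r_{l+1}})^{1-1/n}\le C^{l+1}\int_{B_{r_l'}}1+H^{k+1}\,d\mu_t .
\]
Hence $y_{l+1}\le C^{l+1}y_l^{1+1/n}$, and $y_l\to0$ if $\eta$ is small.
Thus $Dv=0$ almost everywhere on the open set
$B'\cap\{\frac{a+b}2<v<b\}$. By Lemma \ref{l.conv} this set is empty.
\end{proof}

Finally we recall the geometric meaning of \eqref{stareps}. By a
\emph{smooth solution} we mean a smooth function $U$ on an open subset
of some $\R^{m+1}$ which has no critical points and satisfies
\eqref{star}. The level sets of $U$ have the normal $\nu=-DU/|DU|$ and
the mean curvature $H=|DU|^{-1/k}>0$, and they move with velocity
$-H^k\nu$. The divergence theorem shows that they satisfy \eqref{e.out}.
The functions
\[
 U_i(x,z):=u_i(x)-\eps_iz
\]
are smooth solutions on $\Omega\times\R$. They have uniformly bounded
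gradients and converge locally uniformly to $u(x)$.

\section{The flat case}\label{s.flat}

In this section $U$ is a smooth solution in $\R^{m+1}$, and $D_r$
denotes a ball in $\R^m$. Constants depend only on $m$ and $k$ unless we
indicate otherwise.

\begin{defi}
We say that $U$ is \emph{$(\delta,r)$-flat} at $p$ in the direction of a
unit vector $e$ if it is defined on $B_r(p)$ and, for $q\in B_r(p)$,
\begin{align*}
 U(q)&<U(p)-\delta^{1-k}r^{k+1}
   &&\text{whenever }\lan q-p,e\ran\geq\delta r,\\
 U(q)&>U(p)+\delta^{1-k}r^{k+1}
   &&\text{whenever }\lan q-p,e\ran\le-\delta r .
\end{align*}
\end{defi}

Here $\delta^{1-k}r^{k+1}$ is the time in which a hypersurface of mean
curvature $\delta/r$ travels the distance $\delta r$.

\begin{prop}\label{p.flat}
There is $\delta_0>0$ with the following property. Suppose that $U$ is
$(\delta_0,r)$-flat in the direction $e$ at every point of a ball
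$B_\rho(p)$, and that $|DU|\le L$. Then on $B_{\rho/2}(p)$ the function
$|DU|^{-1}$ and all derivatives of $U$ are bounded by constants which
depend only on $m,k,r,\rho,L$ and the order of the derivative.
\end{prop}

The proof is by improvement of flatness. The use of sliding paraboloids
for this purpose goes back to Savin \cite{Sa}, see \cite{Y} for the
parabolic case. Those results do not apply here, because \eqref{star}
degenerates on planes.

Let $U_j$ be smooth solutions with $U_j(0)=0$ which are
$(\delta_j,1)$-flat at $0$ in the direction $e_{m+1}$, where
$\delta_j\to0$. We write points as $(x,\delta_jz)$, call $z$ the
\emph{height}, and put $\Gamma_j(\tau)=\{U_j=\delta_j^{1-k}\tau\}$. For
$(x,\tau)\in Q:=D_{3/4}\times(-1,1)$ let $\oh_j(x,\tau)$ and
$\uh_j(x,\tau)$ be the largest and the smallest height of
$\Gamma_j(\tau)$ over $x$. These functions take values in $(-1,1)$ and
are nonincreasing in $\tau$.

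\begin{lem}\label{l.comp}
Along a subsequence, $\oh_j$ and $\uh_j$ converge locally uniformly in
$Q$ to the same continuous function $h$. In the viscosity sense,
\begin{equation}\label{e.lim}
 -\Delta h\geq0\qquad\text{and}\qquad h_\tau+(-\Delta h)_+^k=0 .
\end{equation}
\end{lem}

\begin{proof}
Let $\oh$ be the upper relaxed limit of $\oh_j$, and $\uh$ the lower
relaxed limit of $\uh_j$. We choose a subsequence along which the
corresponding hypographs and epigraphs converge as closed sets, so that
passing to further subsequences does not change $\oh$ and $\uh$.

Near a point where $\oh_j$ is touched from above, or $\uh_j$ from below,
by a smooth function, the flow is a smooth graph $z=f(x,\tau)$ with
upward normal $\nu$. There
\begin{equation}\label{e.graph}
 -f_\tau=(1+o(1))(H/\delta_j)^k,\qquad 0<H/\delta_j=-a^{pq}f_{pq},\qquad
 a^{pq}=\delta^{pq}+o(1),
\end{equation}
where the errors tend to zero as $j\to\infty$ if $|Df|$ stays bounded.
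It follows that $\oh$ is a subsolution of the equation in \eqref{e.lim},
and that $\uh$ is a supersolution with $-\Delta\uh\geq0$. The last
inequality contains no time derivative, so each $\uh(\cdot,\tau)$ is
superharmonic.

It remains to show that $\oh\le\uh$. Suppose that
$\uh(x_0,\tau_0)=a$ and $\oh(x_0,\tau_0)>a+3\eta$, where $0<\eta<1$. We
translate $x_0$ to the origin and fix a small $r>0$. In what follows $j$
is large, and $c,\sigma,\sigma'>0$ depend on $\eta$ but not on $r$ or $j$.

\smallskip\noindent
1) \emph{A definite part of some level set is high.}
Let $I=[\tau_0-2r^{2k},\tau_0-r^{2k}]$. By monotonicity there are
$x_j\to0$ with $\oh_j(x_j,\tau)>a+3\eta$ for all $\tau\in I$. Put
$M=32/r^2$ and $\sigma=\sqrt\eta/8$. For $y\in D_{\sigma r}$ and
$\tau\in I$ let
\[
 g_y(\tau):=\max_{x\in\bar D_r}\Big(\oh_j(x,\tau)-\frac M2|x-y|^2\Big).
\]
Then $g_y\geq a+2\eta$. So the maximum is attained inside $D_r$, at a
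point of height at least $a+2\eta$. Each $g_y$ is nonincreasing with
values in $[-1,1]$. By Fubini's theorem there is $\tau_j\in I$ such that
$-g_y'(\tau_j)\le6r^{-2k}$ for at least half of the points $y$.

At the contact point of such a $y$ we have $f_\tau=g_y'$, so
$H/\delta_j\le CM$ by \eqref{e.graph}. The matrix $I-D^2f/M$ is
therefore nonnegative with bounded trace. It is the differential of the
map $x\mapsto y=x-Df/M$. By the area formula, the set $Z_j$ of points of
$\Gamma_j(\tau_j)$ over $D_r$ with height at least $a+2\eta$ has area at
least $cr^m$.

\smallskip\noindent
2) \emph{Some high point is touched from below.}
Put $M'=8/(\sigma'r)^2$. For $y\in D_{(2-\sigma')r}$, the minimum of
$\uh_j(x,\tau_j)+\frac{M'}2|x-y|^2$ over $\bar D_{2r}$ is attained within
distance $\sigma'r$ of $y$. At the contact point, $I+D^2f/M'$ is
nonnegative. Since $H>0$ its trace is at most $m+o(1)$, and so its
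determinant is at most $1+o(1)$. Hence these contact points have area at
least $|D_{(2-\sigma')r}|-o(1)$.

On the other hand, \eqref{e.out} applied to a thin cylinder shows that
all of $\Gamma_j(\tau_j)$ over $D_{2r}$ has area at most
$|D_{2r}|+o(1)$. If $\sigma'$ is small, one of the contact points must
therefore lie in $Z_j$. The touching paraboloid shows that
$\uh_j(\cdot,\tau_j)\geq a+\eta$ on a ball of radius $cr$ in $D_{2r}$.
We pass to the limit along a subsequence. By monotonicity,
$\uh(\cdot,\tau_1)\geq a+\eta$ on such a ball, where
$\tau_1=\tau_0-3r^{2k}$.

\smallskip\noindent
3) \emph{Conclusion.}
By lower semicontinuity, $\uh\geq a-\omega(r)$ on
$\bar D_{6r}\times[\tau_1,\tau_0]$, where $\omega(r)\to0$ as $r\to0$. The
mean value inequality gives $\uh(\cdot,\tau_1)\geq a-\omega(r)+c$ on
$\bar D_{2r}$. Since $k>1$, the function
\[
 a-\omega(r)+c\Big(1-\frac{|x|^2}{4r^2}-\frac{\tau-\tau_1}{6r^{2k}}\Big)
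\]
is a strict subsolution once $c$ has been decreased so that
$(mc/2)^k<c/6$. It lies below $\uh$ on the parabolic boundary of
$D_{2r}\times[\tau_1,\tau_0]$, and hence inside. At $(0,\tau_0)$ this
gives $a\geq a-\omega(r)+c/2$, which is false for small $r$.
\end{proof}

The next lemma is a viscosity version of a speed estimate in the style
of Tso \cite{T}.

\begin{lem}\label{l.lip}
Let $h:Q\to[-1,1]$ be continuous, nonincreasing in $\tau$, and a
viscosity solution of \eqref{e.lim}. Then there is $b\in\R^m$ with
$|b|\le C$ such that
\[
 |h(x,\tau)-h(0,0)-\lan b,x\ran|\le C\big(|x|^{7/4}+|\tau|\big)
 \qquad\text{for }|x|,|\tau|\le\tfrac18 .
\]
\end{lem}

\begin{proof}
Let $z=\sqrt{h+2}$, so that $1\le z\le\sqrt3$. On the set where
$\phi(x,s):=\frac14-|x|^2-s^2$ is positive, put $\psi=L\phi^{-2k}$. We
claim that for large $L=L(m,k)$,
\begin{equation}\label{e.claim}
 z(x,s)-z(x,t)\le(t-s)\psi(x,s)\qquad
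 \text{if }\phi(x,s)>0\text{ and }s\le t\le\tfrac23 .
\end{equation}
Otherwise the function
\[
 z(x,s)-z(y,t)-(t-s)\psi(x,s)-\frac{|x-y|^2}{2\eta},
 \qquad |y|\le\tfrac23,\quad s\le t\le\tfrac23,
\]
has a positive supremum, which is bounded below independently of $\eta$.
For small $\eta$, uniform continuity keeps $\ell:=t-s$ away from zero
near the supremum, while $\ell\psi\le1$. So the supremum is attained at
an interior point. Write $z_1=z(x,s)$, $z_2=z(y,t)$ and $q=(x-y)/\eta$
there, and note that $z_1-z_2\geq\ell\psi$.

The theorem on sums \cite[Theorem 3.2]{CIL} gives limiting jets of $z$
at $(x,s)$ and at $(y,t)$. Their spatial gradients are $q+\ell D\psi$
and $q$, and their time derivatives are $-\psi+\ell\psi_s$ and $-\psi$.
Their spatial Hessians $X,Y$ satisfy $\tr X-\tr Y\le\ell\Delta\psi$, up
to an error that can be taken arbitrarily small. Since
$-\Delta h=-2z\Delta z-2|Dz|^2$, equation \eqref{e.lim} gives
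\begin{align*}
 -\tr X-\frac{|q+\ell D\psi|^2}{z_1}
   &\le(2z_1)^{\frac1k-1}\big(\psi+\ell|\psi_s|\big)^{\frac1k},\\
 -\tr Y-\frac{|q|^2}{z_2}&\geq(2z_2)^{\frac1k-1}\psi^{\frac1k}.
\end{align*}
We subtract the first line from the second. By the Cauchy--Schwarz
inequality,
\[
 \frac{|q+\ell D\psi|^2}{z_1}-\frac{|q|^2}{z_2}
 \le\frac{\ell^2|D\psi|^2}{z_1-z_2}\le\frac{\ell|D\psi|^2}{\psi},
\]
so the difference of the left hand sides is at most
$C\ell\psi\phi^{-2}$. Because $k>1$, the difference of the right hand
sides is at least
\[
 \psi^{1/k}\big(c(z_1-z_2)-C\ell/\phi\big)\geq\tfrac c2\,\ell\psi^{1+1/k}
\]
for large $L$. Thus $L^{1/k}\phi^{-2}=\psi^{1/k}\le C\phi^{-2}$. This is
false for large $L$, and \eqref{e.claim} follows.

Hence $h$ is uniformly Lipschitz in $\tau$ on
$D_{1/4}\times(-\frac14,\frac14)$. Then \eqref{e.lim} gives
$0\le-\Delta h(\cdot,0)\le C$ on $D_{1/4}$, and we conclude by the
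interior $C^{1,3/4}$ estimate for the Laplacian.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.flat}]
1) There are $\vartheta,\delta_1\in(0,1)$ such that for
$\delta\le\delta_1$, if $U$ is $(\delta,r)$-flat at a point in the
direction $e$, then it is $(\vartheta^{1/2}\delta,\vartheta r)$-flat there
in a direction $e'$ with $|e-e'|\le C\delta$. To see this, choose
$\vartheta\le\frac18$ such that the constant of Lemma \ref{l.lip} satisfies
\[
 C\big(\vartheta^{7/4}+\vartheta^{(k+3)/2}\big)\le\tfrac14\vartheta^{3/2}.
\]
If no $\delta_1$ works, we obtain after rescaling a sequence as in Lemma
\ref{l.comp}. Its limit satisfies $h(0,0)=0$, and
$|h-\lan b,x\ran|\le\frac14\vartheta^{3/2}$ for $|x|\le\vartheta$ and
$|\tau|\le\vartheta^{(k+3)/2}$. Now
$(\vartheta^{1/2}\delta_j)^{1-k}\vartheta^{k+1}
=\delta_j^{1-k}\vartheta^{(k+3)/2}$. So for large $j$ the solution $U_j$
has the improved flatness in the direction of $(-\delta_jb,1)$, a
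contradiction.

We iterate this at every point of $B_\rho(p)$. The directions converge
to the normal at that point. If $\delta_0$ is small, we find that
$|\nu-e|\le\frac1{10}$ on $B_\rho(p)$, and that the level sets are graphs
with uniform $C^{1,1/2}$ bounds.

\smallskip\noindent
2) We bound $H$ from above by the method of \cite{T,EH}. On the moving
level sets let $\CL=(kH^{k-1})^{-1}\p_t-\Delta$. Both $w=H^k$ and
$v=\lan\nu,e\ran$ satisfy $\CL f=|A|^2f$. Put $G=v-\frac12$ and
$\phi(q)=\rho^2-|q-p|^2$. Then $v/G\geq2$,
$|\nabla\log G|^2\le\frac12|A|^2$ and $\CL\phi\le C(1+H)$, where now $C$
may depend on $\rho$. At a maximum point of
$\log w-\log G+k\log\phi$ in $B_\rho(p)$ we have
$|\nabla\log w|^2\le2|\nabla\log G|^2+C\phi^{-2}$. Using
$\CL\log f=\CL f/f+|\nabla\log f|^2$, we obtain there
\[
 0\le|A|^2-2|A|^2+|\nabla\log G|^2+\frac{C(1+H)}{\phi}+\frac C{\phi^2}
 \le-\frac{H^2}{2m}+\frac{CH}\phi+\frac C{\phi^2}.
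\]
So $H\phi\le C$ at this point, and hence everywhere in $B_\rho(p)$.

\smallskip\noindent
3) On $B_{3\rho/4}(p)$ we now have $L^{-1/k}\le H\le C$. There the flow
is locally a graph $f(x,t)$ which solves
\[
 f_t=-\sqrt{1+|Df|^2}\,\Psi\big(-a^{pq}(Df)f_{pq}\big).
\]
Here $\Psi(s)=s^k$ on the range of $H$, and we extend $\Psi$ linearly to
a convex $C^1$ function. As $f$ is Lipschitz in $t$ and $C^{1,1/2}$ in
$x$, its gradient is H\"older continuous in $(x,t)$. So $f$ solves a
uniformly parabolic equation which is concave in $D^2f$ and has H\"older
continuous coefficients. The interior $C^{2,\alpha}$ estimate for such
equations \cite{LW} and Schauder theory give the remaining bounds.
\end{proof}

We also need a local form of the avoidance principle. For $k=1$ an
estimate of this type is due to Ilmanen, see \cite{CDS}.

\begin{lem}\label{l.avoid}
Let $\kappa=2k/(k-1)$. There is $d_0\in(0,1)$ with the following
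property. Let $U$ be a smooth solution on $B_3$, let $0<t_1\le1$, and let
$A,A'$ be disjoint subsets of $\{U\le t_1\}$ which are relatively open
and closed. Put $A_t=A\cap\{U\le t\}$ and $A_t'=A'\cap\{U\le t\}$. If
$0<d\le d_0$ and $\dist(A_0\cap B_2,A_0'\cap B_2)>d$, then
\[
 |x-y|>\psi(x,t):=d\,e^{-t/4}(1-|x|^2)^\kappa\qquad
 \text{for }x\in A_t\cap B_1,\ y\in A_t',\ 0\le t\le t_1 .
\]
\end{lem}

\begin{proof}
Otherwise there is a first time $t>0$ at which $Z=|x-y|-\psi(x,t)$
vanishes for some $x,y$. Then $\phi:=1-|x|^2>0$, since $A$ and $A'$ are
disjoint. Put $\omega=(x-y)/|x-y|$. For small $d_0$ we have
$|D\psi|\le\frac12$. So both points lie on $\{U=t\}$, with
$\nu(y)=-\omega$ and with $\nu(x)$ a positive multiple of $\omega-D\psi$.

Choose orthonormal bases $\xi_l,\eta_l$ of the two tangent spaces with
$|\xi_l-\eta_l|\le C|D\psi|$. We sum the second derivatives of $Z$ along
the pairs of geodesics with these initial velocities, and obtain
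\[
 |\omega-D\psi|\,H(x)+H(y)\le C\Big(\frac{|D\psi|^2}\psi+|D^2\psi|\Big)
 \le Cd\,\phi^{\kappa-2}.
\]
If $x$ and $y$ follow the flow, then $\p_tZ\le0$. As $(\kappa-2)k=\kappa$,
this gives
\[
 \tfrac14\psi\le|\omega-D\psi|\,H(x)^k+H(y)^k\le Cd^k\phi^\kappa
 \le Cd^{k-1}\psi ,
\]
which is impossible for small $d_0$.
\end{proof}

\section{The argument}\label{s.arg}

From now on $2\le n\le6$. We first describe the limits of rescalings that
sweep out almost no volume. The following three results will be used.
\begin{itemize}
\item[(A)] If the reduced boundaries of sets $E_j\to E$ have locally
bounded first variation and converge to an integral varifold $V$, then
the multiplicity of $V$ is odd exactly on $\p^*E$, up to a null set
\cite{W09}.
\item[(B)] Let $V$ be a stationary integral $n$-varifold in $\rne$,
$n\le6$, whose regular part satisfies the stability inequality. Suppose
that $\spt V$ nowhere consists of three or more $C^{1,\alpha}$
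hypersurfaces meeting transversally along a common boundary. Then
$\spt V$ is a smooth embedded hypersurface \cite{Wi}.
\item[(C)] For $n\le6$, a properly embedded stable minimal hypersurface
of $\rne$ with Euclidean area growth is a union of parallel hyperplanes
\cite{SS}.
\end{itemize}

\begin{prop}\label{p.static}
Let $v_j$ be rescalings of $u$ whose domains exhaust $\rne$, let $a<b$,
and suppose that $|\{a<v_j<b\}\cap B_R|\to0$ for every $R$. Then there
are a subsequence and a closed convex set $K$, which is empty, a
hyperplane, a slab, a half-space or all of $\rne$, such that:
\begin{itemize}
\item[(i)] on each compact set disjoint from $K$ we have $v_j<b$ for
large $j$;
\item[(ii)] on each compact subset of the interior of $K$ we have
$v_j\geq b$ for large $j$;
\item[(iii)] each point of $K$ is a limit of points $x_j$ with
$v_j(x_j)>a$.
\end{itemize}
\end{prop}

\begin{proof}
Denote the measures of $v_j$ by $\mu^j_t$. The hypothesis says that
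$\int_a^b\int_{B_R}H^kd\mu^j_t\,dt\to0$. By \eqref{e.area} we can choose
times $t_j\in(a,\frac{a+b}2)$, admissible in Lemma \ref{l.int}, with
$\int_{B_R}H\,d\mu^j_{t_j}\to0$ for every $R$. By \eqref{e.var} and
Allard's compactness theorem \cite{Al}, a subsequence of the boundaries
$\p^*\{v_j>t_j\}$ converges to a stationary integral varifold $V$ with
Euclidean area growth. We may also assume that $\{v_j>t_j\}\to E$ in
$L^1_{\rm loc}$. Then $E$ is, up to a null set, a union of components of
$\rne\setminus\spt V$. We call the other components \emph{free}, and put
$K=E\cup\spt V$.

Inequality \eqref{e.out} passes to the limit. Taking
$\phi=(1-\dist(\cdot,G)/s)_+$, we obtain for every compact set $G$
\begin{equation}\label{e.fill}
 \|V\|(G)\le\liminf_{s\to0}\frac1s\,
 \big|\{0<\dist(\cdot,G)<s\}\setminus E\big| .
\end{equation}
We use this in four ways.

First let $G$ be a small disc in the regular part of $V$. By
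\eqref{e.fill} its multiplicity is at most the number of its free sides.
By (A) the two numbers have the same parity, so they are equal. In other
words, the mass of $V$ is the area of the boundaries of the free
components, counted from within.

Next let $G$ consist of a compact smooth piece of the regular part,
together with the region under the normal graph of $\lambda\zeta$ on each
free side. Here $\zeta\geq0$ is supported in the interior of the piece,
and $\lambda>0$ is small. Then \eqref{e.fill} says that the graphs have
no less area than the piece, counted with multiplicity. Letting
$\lambda\to0$ gives the stability inequality for $\zeta\geq0$, and hence
for all test functions.

Suppose now that three or more sheets meet transversally along a common
boundary. The tangent cone there consists of at least three
half-hyperplanes, and it inherits \eqref{e.fill} and the description of
the multiplicity. Each half-hyperplane borders a free wedge, so there are
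at least two free wedges, and one of them has an angle less than $\pi$.
Let $G$ be the part of the cone in a long cylinder about its edge,
together with a triangular prism that fills the corner of this wedge. The
triangle inequality saves an area of order $R^{n-1}$, where $R$ is the
length of the cylinder, while the ends cost $O(R^{n-2})$. This
contradicts \eqref{e.fill}.

By (B) and (C), $\spt V$ is thus a finite union of parallel hyperplanes.
Finally, no slab between two of them is free, since filling it over a
large disc would violate \eqref{e.fill}. As every hyperplane has a free
side, $K$ has one of the stated forms, and $E$ is its interior.

Property (iii) is clear from the construction. Let $B'\Subset B$ be balls
with $\bar B\cap\spt V=\emptyset$. By \eqref{e.bal}, for $\phi\geq0$ and
almost all $t\in(t_j,b)$,
\[
 \mu^j_t(\phi)\le\mu^j_{t_j}(\phi)+\int_{\{a<v_j<b\}}|D\phi|\,dx .
\]
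So $\mu_t^j(B)\to0$ uniformly for these $t$. By Lemma \ref{l.clear}, for
large $j$ either $v_j\le\frac{a+3b}4$ on $B'$ or $v_j\geq b$ on $B'$. The
convergence in $L^1$ shows that the first case occurs if $B$ is free and
the second if $B\subset E$. This proves (i) and (ii).
\end{proof}

The next lemma says that every passage through the region already swept
out widens at the natural rate, however narrow it is to begin with. It
takes the place of White's expanding hole and sheeting theorems
\cite{W00}.

\begin{lem}\label{l.thick}
There is $\Lambda$ with the following property. Let $v$ be a rescaling of
$u$, let $\delta>0$, and let $\sigma$ be a path in $\{v<t\}$ whose
$\Lambda\delta$-neighbourhood lies in the domain of $v$. Put
$t'=t+\Lambda\delta^{k+1}$. Then there is a path $\sigma'$, within
distance $4\delta$ of $\sigma$, whose $\delta$-neighbourhood lies in
$\{v<t'\}$. Each endpoint of $\sigma$ is joined to the corresponding
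endpoint of $\sigma'$ by a path of length at most $4\delta$ in
$\{v<t'\}$.
\end{lem}

\begin{proof}
We claim that there is $\Lambda_0$ such that, if $v$ is defined on
$B_{\Lambda_0\rho}(p)$ and $v<t$ on $B_\rho(p)$, then for some unit
vector $e$
\begin{equation}\label{e.half}
 v<t+\Lambda_0\rho^{k+1}\quad\text{on}\quad
 \{x\in B_{6\rho}(p):\lan x-p,e\ran\geq-\rho/2\}.
\end{equation}
If not, there are rescalings $v_j$ on $B_j$ with $v_j<0$ on $B_1$ for
which \eqref{e.half} fails with $p=0$, $t=0$, $\rho=1$ and
$\Lambda_0=j$. Choose $R_j\to\infty$ with $|B_{R_j}|/j\to0$. For some
integer $0\le l_j<j$, the set $\{l_j<v_j<l_j+1\}\cap B_{R_j}$ has volume
at most $|B_{R_j}|/j$. Apply Proposition \ref{p.static} to $v_j-l_j$ and
the interval $(0,1)$. By (iii) the convex set $K$ misses $B_1$, so it
lies in a half-space $\{\lan x,e\ran\le-1\}$. Then (i) gives
\eqref{e.half} for large $j$, a contradiction.

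Now suppose that the $\rho$-neighbourhood of a path lies in $\{v<t\}$.
Choose points $p_0,\dots,p_N$ along it, including the endpoints, with
$|p_l-p_{l+1}|\le\rho/2$. Let $e_l$ be the vector given by
\eqref{e.half} at $p_l$. We join $p_l+3\rho e_l$ to $p_l+3\rho e_{l+1}$
by a shortest arc on the sphere $\p B_{3\rho}(p_l)$, and continue by a
segment to $p_{l+1}+3\rho e_{l+1}$.

Let $x$ be within $2\rho$ of a point $p_l+3\rho e$ of the arc. Then
$\lan x-p_l,e\ran>0$. If $e_{l+1}\ne-e_l$, then $e$ is a nonnegative
combination of $e_l$ and $e_{l+1}$, so $\lan x-p_l,e_l\ran\geq0$ or
$\lan x-p_l,e_{l+1}\ran\geq0$. If $e_{l+1}=-e_l$ this alternative is
trivial. Hence $x$ lies in the set \eqref{e.half} belonging to $p_l$ or
to $p_{l+1}$. Points within $2\rho$ of the segment lie in the set
belonging to $p_{l+1}$. So the $2\rho$-neighbourhood of the new path lies
in $\{v<t+\Lambda_0\rho^{k+1}\}$. The new path is within $4\rho$ of the
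old one, and corresponding endpoints are joined by segments of length
$3\rho$ in the same set.

Since $\{v<t\}$ is open, we can start this construction from $\sigma$
with $\rho=2^{-l}\delta$ for some large $l$. We repeat it $l$ times.
Summing the two geometric series proves the lemma with
$\Lambda=\Lambda_0+4$.
\end{proof}

We can now prove the regularity criterion. Let $P_r(x_0)$ denote the
ball of the metric $d_{\rm par}$.

\begin{prop}\label{p.crit}
Suppose that $x_0\in\Omega$ and
\begin{equation}\label{e.dens}
 \lim_{r\to0}r^{-n}\int_{P_r(x_0)}H\,dx=0 .
\end{equation}
Then $x_0$ is regular, and $u_i\to u$ smoothly near $x_0$.
\end{prop}

\begin{proof}
Let $v_r(x)=r^{-k-1}(u(x_0+rx)-u(x_0))$, and let $U_i^r$ be the
corresponding rescalings of $U_i$. For fixed $R$ and $T$ put
$F=B_R\cap\{|v_r|<T\}$. By H\"older's inequality,
\[
 |F|\le\Big(\int_F|Dv_r|\,dx\Big)^{\frac1{k+1}}
 \Big(\int_F|Dv_r|^{-1/k}dx\Big)^{\frac k{k+1}} .
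\]
The first factor is bounded by \eqref{e.area}, and the second tends to
zero with $r$ by \eqref{e.dens}. So Proposition \ref{p.static} applies
along every sequence $r_j\to0$ and on every interval $(a,b)$. The
interior of $K$ is the $L^1_{\rm loc}$-limit of $\{v_{r_j}>0\}$, and thus
does not depend on the interval. If $b<0$, then $0\in K$ by (i). Applying
(ii) with $b>0$ shows that $0$ is never an interior point of $K$.

\smallskip\noindent
1) \emph{Suppose that some limit has nonempty interior.}
Take $\delta_0$ from Proposition \ref{p.flat} with $m=n+1$, put
$T=\delta_0^{1-k}+2$, and let $K$ belong to the interval $(-T-1,-T)$. On
a small ball $\bar B_\rho$, $\rho\le1$, the set $K$ agrees with a
half-space $\{\lan x,e\ran\le0\}$. We use (i) for this interval and (ii)
for $(-T-1,T)$. For a suitable $r=r_j$ we find on $\bar B_\rho$ that
\[
 v_r<-T\ \text{ where }\lan x,e\ran\geq\delta_0\rho/4,\qquad
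 v_r\geq T\ \text{ where }\lan x,e\ran\le-\delta_0\rho/4 .
\]
Choose a ball about $0\in\R^{n+2}$, of radius at most $\delta_0\rho/4$,
on which $|v_r|<1$. For large $i$ the solution $U_i^r$ is
$(\delta_0,\rho/2)$-flat in the direction $(e,0)$ at each point of this
ball. By Proposition \ref{p.flat}, the $U_i^r$ converge smoothly near $0$
and their gradients stay away from zero. This gives the assertion.

\smallskip\noindent
2) \emph{Suppose that all limits have empty interior.}
We show that this is impossible. For $b<0$ the set $K$ is now a
hyperplane through $0$. By (i) and (iii), the hyperplane of a later
interval is contained in that of an earlier one, so they coincide. Hence
there are unit vectors $e_r$ such that for each fixed $t<0$
\begin{equation}\label{e.plane}
 \dist_{\rm Hausdorff}\big(\{v_r\geq t\}\cap\bar B_4,\
 e_r^\perp\cap\bar B_4\big)\to0\qquad\text{as }r\to0 .
\end{equation}
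Fix $\theta\in(0,\frac14)$ with $e^{-1/4}(1-4\theta^2)^\kappa\geq\frac12$,
and put $\lambda=\frac12\theta^{k+1}$. Fix $\delta<\theta/10$ with
$\Lambda\delta^{k+1}<\lambda/2$. From now on $r$ is small. By
\eqref{e.plane} we have $e_{\theta r}=\pm e_r+o(1)$. When comparing these
two scales we may take the sign to be $+$, since the quantity $d(r)$
below does not depend on it.

Let $O_r^\pm$ be the component of $\{v_r<-\lambda\}\cap B_3$ which
contains the cap $\{x\in B_3:\pm\lan x,e_r\ran>\delta/2\}$. These two
components are distinct. Otherwise we apply Lemma \ref{l.thick} to a path
from $e_r$ to $-e_r$. The new path still crosses $e_r^\perp$. So
$\{v_r<-\lambda/2\}$ contains a ball of radius $\delta$ in $B_4$ with
centre on $e_r^\perp$, in contradiction to \eqref{e.plane}.

Consequently the sets
\[
 X_r^\pm:=O_r^\pm\cap\{v_r\le-1\}\cap\bar B_2
\]
are compact and disjoint. Their distance $d(r)$ is positive, and
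$d(r)\to0$ as $r\to0$ by \eqref{e.plane}.

Next we check that the two sides match at consecutive scales:
\begin{equation}\label{e.match}
 \theta X_{\theta r}^\pm\subset
 O_r^\pm\cap\{v_r\le-2\lambda\}\cap\bar B_{2\theta}.
\end{equation}
A point $x\in\theta X^\pm_{\theta r}$ satisfies $|x|\le2\theta$ and
$v_r(x)\le-2\lambda$. Apply Lemma \ref{l.thick} to the constant path at
$x$, with $t=-3\lambda/2$. It shows that $x$ is joined to one of the two
caps by a path in $\{v_r<-\lambda\}\cap B_{3\theta}$. Dilated by
$1/\theta$, this path lies in $\{v_{\theta r}<-\lambda\}\cap B_3$ and ends
in the cap of the same sign at the scale $\theta r$. As
$O^+_{\theta r}\ne O^-_{\theta r}$, this proves \eqref{e.match}.

Finally we apply Lemma \ref{l.avoid} on $B_3\subset\R^{n+2}$ to
$U=U_i^r+1+\lambda/4$, with $t_1=1-3\lambda/2$. For large $i$,
\[
 \{U\le0\}\subset\{v_r\le-1\},\qquad
 \{v_r\le-2\lambda\}\subset\{U\le t_1\}\subset\{v_r<-\lambda\},
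\]
where $v_r$ is extended constantly in the last variable. So we can take
for $A$ and $A'$ the parts of $\{U\le t_1\}$ over $O_r^+$ and $O_r^-$,
and for $d$ any number less than $\min\{d(r),d_0\}$. With
\eqref{e.match} and the choice of $\theta$, the lemma gives
$\theta\,d(\theta r)\geq\frac12\min\{d(r),d_0\}$. Hence
\[
 d(\theta r)\geq2\min\{d(r),d_0\}\qquad\text{for all small }r .
\]
Iterating, we get $d(\theta^lr)\geq d_0$ for all large $l$. This
contradicts $d(r)\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.reg}]
We use a covering argument as in \cite{CKN}. By Proposition
\ref{p.crit}, $S$ is contained in the union of the sets
\[
 S_l:=\Big\{x\in\Omega:\ \limsup_{r\to0}r^{-n}\int_{P_r(x)}H\,dx
 >1/l\Big\}.
\]
Vitali's covering lemma in the metric $d_{\rm par}$ gives
$\CH^n_{\rm par}(S_l)\le Cl\int_OH\,dx$ for every open set $O$ with
$S_l\subset O\subset\Omega$. Since $H\in L^1(\Omega)$ and
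$\CH^n\le\CH^n_{\rm par}$, the set $S_l$ has Lebesgue measure zero. So
the integral can be made arbitrarily small, and
$\CH^n_{\rm par}(S_l)=0$. The statement on singular times follows from
$|u(x)-u(y)|\le d_{\rm par}(x,y)^{k+1}$.
\end{proof}

We are now in a position to apply the capacity argument of Metzger and
Schulze \cite{MS}.

\begin{lem}\label{l.defect}
The defect measure $\gamma$ vanishes.
\end{lem}

\begin{proof}
By \eqref{e.div} we have $\beta=\Div\nu$. On the regular set
$\Div\nu=H$ holds classically, so $\gamma$ is carried by $S$. Let
$Z\subset S$ be compact. Since $\CH^n(Z)=0$, we can cover $Z$ by finitely
many small balls $B_{r_l}(x_l)$ with $\sum r_l^n$ as small as we wish.
The function $\zeta=\max_l(2-|x-x_l|/r_l)_+$ is at least $1$ on $Z$. By
\eqref{e.div},
\[
 \gamma(Z)\le\int\zeta\,d\beta\le\int|D\zeta|\,dx\le C\sum_lr_l^n .
\]
Hence $\gamma(Z)=0$, and so $\gamma=0$.
\end{proof}

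\begin{proof}[Proof of Theorem \ref{t.eq} and Corollary \ref{c.drop}]
Let $t>0$. The set $\{u=t\}$ is compact in $\Omega$, and its regular
points belong to $\p^*\{u>t\}$. As $\CH^n(S)=0$, we get
$\mu_t=\CH^n\res\{u=t\}$. Cover $S\cap\{u=t\}$ by finitely many balls
with $\sum r_l^n$ small. By \eqref{e.area} these balls have small
$\mu_s$-measure for every $s$. Away from them, $\{u=s\}$ converges
smoothly to $\{u=t\}$ as $s\to t$. So $\mu_t$ is continuous for $t>0$.

Since $Du\ne0$ almost everywhere, $\{u=0\}$ is a null set. Thus
$\mu_0=\CH^n\res\p\Omega$, and $\{u>t\}\to\Omega$ in $L^1$ as $t\to0$.
Letting $\phi$ increase to the characteristic function of $\Omega$ in
\eqref{e.out} gives $\mu_t(\rne)\le|\p\Omega|$. Together with the lower
semicontinuity of perimeter, this shows that $\mu_t\to\mu_0$.

By Lemma \ref{l.defect} and the coarea formula, \eqref{e.bal} turns into
\eqref{e.main} for almost all $0<t_1<t_2$. Here $\phi$ need not have
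compact support, because $\{u\geq t_1\}$ is compact in $\Omega$. Both
sides of \eqref{e.main} are continuous in $t_1$ and $t_2$, so the
identity holds for all $0\le t_1\le t_2$. Finally $\mu_t=0$ for
$t\geq\max u$, and by continuity the area tends to zero at the extinction
time.
\end{proof}

\section{The variational principle}\label{s.var}

With the defect removed, $\nu$ is a vector field of length one and
divergence $H$ on all of $\Omega$. It can therefore serve as a
calibration.

\begin{proof}[Proof of Theorem \ref{t.var}]
Let $v$ be Lipschitz with $\{v\ne u\}\Subset\Omega$. We have
$|Dv|\geq-\lan Dv,\nu\ran$, with equality for $v=u$. By \eqref{e.div} and
Lemma \ref{l.defect},
\[
 \int_\Omega|Dv|-|Du|\,dx\geq-\int_\Omega\lan D(v-u),\nu\ran\,dx
 =\int_\Omega(v-u)H\,dx ,
\]
which says that $J_u(u)\le J_u(v)$.

Taking $\phi=1$, $t_1=0$ and $t_2=\max u$ in \eqref{e.main} gives
$\int_\Omega H\,dx=|\p\Omega|$. Every regular point satisfies
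\eqref{e.dens}, so $H_i\to H$ almost everywhere by Proposition
\ref{p.crit}. Therefore $(H-H_i)_+\to0$ in $L^1$ by dominated
convergence. By \eqref{e.L1} we have
$\int_\Omega H_i\,dx\le\int_\Omega H\,dx$, and hence
\[
 \int_\Omega|H_i-H|\,dx\le2\int_\Omega(H-H_i)_+\,dx\to0 .\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} W.~K. Allard, \emph{On the first variation of a varifold},
Ann. of Math. (2) \textbf{95} (1972), 417--491.

\bibitem{A12} B.~Andrews, \emph{Noncollapsing in mean-convex mean
curvature flow}, Geom. Topol. \textbf{16} (2012), 1413--1418.

\bibitem{BK} R.~H. Bamler and B.~Kleiner, \emph{On the multiplicity one
conjecture for mean curvature flows of surfaces}, arXiv:2312.02106.

\bibitem{B} K.~A. Brakke, \emph{The motion of a surface by its mean
curvature}, Princeton University Press, 1978.

\bibitem{CKN} L.~Caffarelli, R.~Kohn, and L.~Nirenberg, \emph{Partial
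regularity of suitable weak solutions of the Navier--Stokes equations},
Comm. Pure Appl. Math. \textbf{35} (1982), 771--831.

\bibitem{CDS} O.~Chodosh, J.~M. Daniels-Holgate, and F.~Schulze,
\emph{Mean curvature flow from conical singularities}, Invent. Math.
\textbf{238} (2024).

\bibitem{CIL} M.~G. Crandall, H.~Ishii, and P.-L. Lions, \emph{User's
guide to viscosity solutions of second order partial differential
equations}, Bull. Amer. Math. Soc. \textbf{27} (1992), 1--67.

\bibitem{EH} K.~Ecker and G.~Huisken, \emph{Interior estimates for
hypersurfaces moving by mean curvature}, Invent. Math. \textbf{105}
(1991), 547--569.

\bibitem{ES} L.~C. Evans and J.~Spruck, \emph{Motion of level sets by
mean curvature IV}, J. Geom. Anal. \textbf{5} (1995), 77--114.

\bibitem{HK} R.~Haslhofer and B.~Kleiner, \emph{Mean curvature flow of
mean convex hypersurfaces}, Comm. Pure Appl. Math. \textbf{70} (2017),
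511--546.

\bibitem{HI} G.~Huisken and T.~Ilmanen, \emph{The inverse mean curvature
flow and the Riemannian Penrose inequality}, J. Differential Geom.
\textbf{59} (2001), 353--437.

\bibitem{LU} T.~Laux and A.~Ullrich, \emph{Generic level sets in mean
curvature flow are BV solutions}, arXiv:2301.01097.

\bibitem{MS} J.~Metzger and F.~Schulze, \emph{No mass drop for mean
curvature flow of mean convex hypersurfaces}, Duke Math. J. \textbf{142}
(2008), 283--312.

\bibitem{P} A.~Payne, \emph{Mass drop and multiplicity in mean curvature
flow}, arXiv:2009.14163.

\bibitem{Sa} O.~Savin, \emph{Small perturbation solutions for elliptic
equations}, Comm. Partial Differential Equations \textbf{32} (2007),
557--578.

\bibitem{SS} R.~Schoen and L.~Simon, \emph{Regularity of stable minimal
hypersurfaces}, Comm. Pure Appl. Math. \textbf{34} (1981), 741--797.

\bibitem{S05} F.~Schulze, \emph{Evolution of convex hypersurfaces by
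powers of the mean curvature}, Math. Z. \textbf{251} (2005), 721--733.

\bibitem{S08} F.~Schulze, \emph{Nonlinear evolution by mean curvature and
isoperimetric inequalities}, J. Differential Geom. \textbf{79} (2008),
197--241.

\bibitem{T} K.~Tso, \emph{Deforming a hypersurface by its
Gauss--Kronecker curvature}, Comm. Pure Appl. Math. \textbf{38} (1985),
867--882.

\bibitem{LW} L.~Wang, \emph{On the regularity theory of fully nonlinear
parabolic equations II}, Comm. Pure Appl. Math. \textbf{45} (1992),
141--178.

\bibitem{Y} Y.~Wang, \emph{Small perturbation solutions for parabolic
equations}, Indiana Univ. Math. J. \textbf{62} (2013), 671--697.

\bibitem{W00} B.~White, \emph{The size of the singular set in mean
curvature flow of mean-convex sets}, J. Amer. Math. Soc. \textbf{13}
(2000), 665--695.

\bibitem{W09} B.~White, \emph{Currents and flat chains associated to
varifolds, with an application to mean curvature flow}, Duke Math. J.
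\textbf{148} (2009), 41--62.

\bibitem{Wi} N.~Wickramasekera, \emph{A general regularity theory for
stable codimension 1 integral varifolds}, Ann. of Math. (2) \textbf{179}
(2014), 843--1007.

\end{thebibliography}

\end{document}
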